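\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\lessapprox}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Mo}{\mathrm{Mor}}

\title{Wild Navier--Stokes flows with Leray's bound on the dimension of the singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two strong solutions of the Navier--Stokes equations on the three-dimensional torus can be joined by a weak solution which is continuous in time with values in $L^2$, and smooth away from a set of times of Hausdorff dimension at most $1/2$. For each $s>1/2$, dimension at most $s$ can be achieved together with positive Sobolev regularity and integrable vorticity.
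\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t v+\dv(v\otimes v)+\nabla p-\Delta v=0,\qquad \dv v=0,
\end{equation}
for velocity fields of zero mean on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$. The class of solutions is the one used by Buckmaster, Colombo and Vicol \cite{BCV}.

\begin{definition}[\bf Weak solution]
A \emph{weak solution} on $[0,T]$ is a field $v\in C^0([0,T];L^2(\T^3))$ of zero mean which satisfies \eqref{NS} in the sense of distributions.
\end{definition}

In \cite{BCV}, any two strong solutions are joined by a weak solution whose singular times have dimension less than $1-\beta$, for one very small $\beta>0$. We lower this bound to $1/2$, which is Leray's bound for solutions obeying the energy inequality.

\begin{theorem}[\bf Main result]\label{main}
Let $T>0$, and let $u^{(1)},u^{(2)}\in C^0([0,T];H^3(\T^3))$ be strong solutions of \eqref{NS} of zero mean. There are a weak solution $v$ and a compact set $\Sigma\subset(T/3,2T/3)$ such that
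\begin{equation}\label{join}
v=u^{(1)}\text{ on }[0,T/3],\qquad v=u^{(2)}\text{ on }[2T/3,T],\qquad v\in C^\infty\big(((0,T]\setminus\Sigma)\times\T^3\big),
\end{equation}
and
\[
\dim_{\mathrm H}\Sigma\le 1/2 .
\]
Furthermore, for each $s\in(1/2,1)$ there is $\beta=\beta(s)>0$ with the following property. One can find a weak solution
\[
v\in C^0\big([0,T];H^\beta(\T^3)\cap W^{1,1+\beta}(\T^3)\big)
\]
which satisfies \eqref{join} for a compact set $\Sigma$ of zero $s$-dimensional Hausdorff measure and of upper box-counting dimension at most $1-\beta$.
\end{theorem}

The second assertion contains the main theorem of \cite{BCV}. Section~\ref{outline} reduces Theorem~\ref{main} to an inductive proposition, which is proved in Sections~\ref{blocks}--\ref{gluing}.

\begin{remark}[\bf Non-uniqueness]
Let $u^{(1)}$ be the local strong solution with a given datum in $H^3$, and let $u^{(2)}=(Ae^{-t}\sin x_2,0,0)$, as in \cite{BCV}. Varying $A$ gives infinitely many weak solutions with this datum, each smooth off a set of times of dimension at most $1/2$. Whenever $u^{(1)}(T)\ne u^{(2)}(T)$, uniqueness of strong solutions forces $v$ to have singular times.
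\end{remark}

\begin{remark}[\bf What is not proved]
It is asked in \cite{BCV} whether a nonempty singular set can have zero $1/2$-dimensional Hausdorff measure. Theorem~\ref{main} gives zero $s$-dimensional measure for all $s>1/2$ at once, but it does not settle the endpoint $s=1/2$. We do not claim the bound $1/2$ for the box-counting dimension, and we do not treat hyperdissipation.
\end{remark}

\subsection{Background}
The singular times of a Leray--Hopf solution have dimension at most $1/2$, and in fact zero $1/2$-dimensional measure \cite{Le,Sch}. Non-unique weak solutions were first constructed by Buckmaster and Vicol \cite{BV}, using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. Partial regularity in time was added in \cite{BCV} by means of Isett's gluing technique \cite{Is}. For the sample parameters given in \cite{BCV}, the dimension bound obtained there exceeds $1-10^{-7}$. To our knowledge it has not since been improved in the class $C^0_tL^2_x$. The recent work of Nguyen and Wang \cite{NW}, which builds on \cite{BCK}, concerns a different exponent, the integrability of $\nabla v$.

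Smaller singular sets are known in other settings. Cheskidov and Luo \cite{CL} obtain arbitrarily small dimension in $L^p_tL^\infty_x$, $p<2$, and Cheskidov, Dai and Palasek \cite{CDP1} obtain a single singular time. Neither result bounds the kinetic energy, and a bounded-energy version of the latter is conjectured in \cite{CDP2}. For the Euler and hypodissipative equations, bounds approaching $1/2$ are due to De Rosa and Haffter \cite{DRH} and to Bulut, Huynh and Palasek \cite{BHP}. The constructions of non-unique Leray--Hopf solutions in \cite{HWY,HQSZ} start from singular data, as weak-strong uniqueness requires.

We use several ideas from earlier work. The outer iteration follows \cite{BCV}. Producing a coarse flow from the time-integrated stress of viscously decaying pipe flows is the mechanism of Coiculescu and Palasek \cite{CP} and of \cite{CDP1}. Giving each direction its own time slot goes back to \cite{CL,GR}. Slow variation along one direction weakens the nonlinearity, as in \cite{CG}, and expansions to arbitrary order in fast phases are classical in geometric optics; see for example \cite{Che}. Inverse cascades of a passive scalar under a prescribed drift are constructed in \cite{CLi}. The new ingredient is the self-reproducing step described in Section~\ref{heur}.

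\section{Outline of the proof}\label{outline}

\subsection{Inductive estimates and main proposition}
A \emph{Reynolds pair} $(v,R)$ consists of a divergence-free field $v\in C^0_tC^1_x$ of zero mean and a symmetric tensor $R\in L^\infty_{t,x}$ such that
\[
\partial_tv+\dv(v\otimes v)+\nabla p-\Delta v=\dv R .
\]
On any open time interval where $R=0$, the field $v$ is a bounded solution of \eqref{NS}, hence smooth. We write $\mathcal N_\rho(R)$ for the closed $\rho$-neighbourhood of the temporal support of $R$.

Let $\PP$ be the Leray projector onto fields of zero mean. For $f=\PP f$ put $\RR f=(\nabla+\nabla^T)\Delta^{-1}f$, so that $\dv\RR f=f$. If $(v_1,R_1)$ and $(v_2,R_2)$ are Reynolds pairs, $d=v_1-v_2$, and $\theta(t)$ is Lipschitz, then $v_2+\theta d$ forms a Reynolds pair with the stress
\begin{equation}\label{glue}
\theta R_1+(1-\theta)R_2+\theta'\RR d+(\theta^2-\theta)\,d\otimes d .
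\end{equation}

\begin{proposition}[Main iteration proposition]\label{iter}
For each $s\in(1/2,1)$ there is $b=b(s)\ge2$ such that the following holds for every $\varepsilon>0$ and every $M\ge M_*(s,\varepsilon,T)$. Let $(v,R)$ be a Reynolds pair on $[0,T]$ with
\[
\|v\|_{L^\infty C^1}+\|R\|_{L^\infty}\le M,\qquad \mathcal B:=\mathcal N_{1/M}(R)\subset(0,T).
\]
Then there is a Reynolds pair $(v',R')$ such that:
\begin{enumerate}
\item[(i)] $v'=v$ and $R'=0$ at times outside $\mathcal B$;
\item[(ii)] $\|v'\|_{L^\infty C^1}+\|R'\|_{L^\infty}\le M^b$;
\item[(iii)] $\|R'\|_{L^\infty L^1}\le M^{-1}$ and $\|v'-v\|_{L^\infty L^2}^2\le M^\varepsilon\big(\|R\|_{L^\infty L^1}+M^{-1}\big)$;
\item[(iv)] $\mathcal N_{3/M^b}(R')$ is covered by finitely many intervals $I_k$ with $\sum_k|I_k|^s\le M^{-1}$.
\end{enumerate}
\end{proposition}

\subsection{Cascade stage}\label{heur}
This subsection and the next are informal, and ignore small powers of the parameters. Suppose that we need a stress of size $\Lambda^2$ which varies on the scale $\Lambda^{-1}$. Once per time $\Lambda^{-2}$, and in each cell of side $\Lambda^{-1}$, we launch a straight jet of radius $\sigma\Lambda^{-1}$ and speed $\sigma^{-2}\Lambda$, where $\sigma\ll1$. The jet decays by viscosity, and the time integral of its Reynolds stress supplies what is needed. Its Reynolds number $\sigma^{-1}$ is large, but it is slender enough to be treated perturbatively.

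The jet itself has to be created, and we do this in a \emph{pulse} of duration $\sigma^2\Lambda^{-2}$. A dipole of axial momentum is injected in a \emph{core} of radius $\sigma^2\Lambda^{-1}$. The axial velocity is essentially a passive scalar, and a transverse flow of logarithmic Reynolds number pulls its two signs apart before they can cancel by diffusion. A feedback stress, also placed on cores, maintains and stabilizes this transverse flow.

The stress on the cores has size $\Lambda'^2$ and scale $\Lambda'^{-1}$, where $\Lambda'=\sigma^{-2}\Lambda$. It has the same $L^\infty_tL^1_x$ norm as the stress we started from, but it is needed only for a fraction $\sigma^2$ of the time. We supply it by a new generation of jets. After $J$ generations the stress lives on about $\sigma^{-2J}$ intervals of length about $\sigma^{4J}$, which explains the exponent $1/2$. A jet carries more energy than the stress it supplies, so the first generation is staggered in time to create a reserve.

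\subsection{Gluing stage}
We solve the equations for all generations together, up to an error $M^{C-N}$, while all frequencies stay below $M^C$. Here $C$ does not depend on $N$. Such an error can be moved onto extremely short intervals by \eqref{glue}. For this reason we never need the jets to be stable.

\subsection{Proof of Theorem~\ref{main}}
Let $\theta$ be smooth, equal to $1$ on $[0,2T/5]$ and to $0$ on $[3T/5,T]$. Let $(v_0,R_0)$ be obtained from $(u^{(1)},0)$ and $(u^{(2)},0)$ by \eqref{glue}. Fix $s$, put $\varepsilon=1/(2b)$, take $M_0$ large, and set $M_{q+1}=M_q^b$. Proposition~\ref{iter} produces pairs $(v_q,R_q)$.

By (i), the compact sets $\mathcal K_q=\mathcal N_{2/M_q}(R_q)$ decrease and lie in $(T/3,2T/3)$. Outside $\mathcal K_q$ we have $v_{q'}=v_q$ for all $q'\ge q$. By (iii), for $q\ge1$,
\begin{equation}\label{incr}
\|v_{q+1}-v_q\|_{L^\infty L^2}^2\le 2M_q^{\varepsilon}M_{q-1}^{-1}=2M_{q-1}^{-1/2}.
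\end{equation}
Hence $v_q$ converges in $C^0_tL^2_x$ to a weak solution $v$, and \eqref{join} holds with $\Sigma=\bigcap_q\mathcal K_q$. By (iv), $\Sigma$ has zero $s$-dimensional measure. If $M_{q+1}^{-1}<\rho\le M_q^{-1}$, then (iv) also bounds the measure of the $\rho$-neighbourhood of $\Sigma$ by $M_{q-1}^{-1}\le\rho^{1/b^2}$. So the upper box-counting dimension is at most $1-b^{-2}$.

Interpolating \eqref{incr} with (ii) gives $v\in C^0_tH^{\beta_0}$ for $\beta_0=1/(5b^2)$. Since $H^{\beta_0}$ embeds in a Lebesgue space above $L^2$, we get $v\otimes v\in C^0_tB^{\beta_0}_{p,\infty}$ for some $p=p(\beta_0)>1$. Duhamel's formula and the bound $\|\nabla e^{t\Delta}\PP\dv A\|_{L^p}\lesssim t^{-1+\beta_0/2}\|A\|_{B^{\beta_0}_{p,\infty}}$ then give $v\in C^0_tW^{1,p}$. This proves the second assertion.

For the first assertion, we use an exponent $s_q$ at step $q$, together with $M_{q+1}=M_q^{b(s_q)}$ and $\varepsilon_q=1/(2b(s_{q-1}))$. Then \eqref{incr} is unchanged. The $s_q$ run through the values $\frac12+\frac1k$, $k\ge3$. We pass from a value $s$ to the next value $s'$ once $M_q$ exceeds both $M_*(s',1/(2b(s)),T)$ and $M_*(s',1/(2b(s')),T)$. Since $M_q\to\infty$, we have $s_q\to1/2$. By (iv), $\Sigma$ has zero $s$-dimensional measure for every $s>1/2$. \qed

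\section{Cascade step: the building blocks}\label{blocks}

\subsection{Parameters and tame functions}
Fix $s$ and let $J=\lceil 11/(4s-2)\rceil$. For generations $1\le j\le J$ define
\begin{equation}\label{par}
\begin{gathered}
\kappa_1=M^{200},\quad \kappa_{j+1}=\kappa_j^{20},\quad \lambda=\kappa_J^{100},\qquad
\sigma_1=\lambda^{-2},\quad \sigma_j=\lambda^{-1}\ (j\ge2),\quad r_j=\kappa_j\sigma_j^2,\\
\Lambda_1=\lambda^6,\quad h_j=\kappa_j^{-4}\Lambda_j^{-1},\quad \Lambda_{j+1}=(h_jr_j)^{-1}=\kappa_j^3\sigma_j^{-2}\Lambda_j,\quad \Theta_j=\kappa_j^{-3}\Lambda_j^{-2}.
\end{gathered}
\end{equation}
Jets of generation $j$ have spacing $h_j$, radius $\sigma_jh_j$ and core radius $r_jh_j$. They are launched once per period $\Theta_j$. An integer $N=N(s)$ is fixed in Section~\ref{remove}, and we set $L=2N\log M$.

Constants in $\lesssim$ may depend on $s,T,N$ and on the number of derivatives taken. They do not depend on $M$, on $(v,R)$, or on the jet considered. We write $A\la B$ if $A\lesssim_\epsilon M^\epsilon B$ for every $\epsilon>0$. Thus $L\la1$.

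Let $\xi^0,\dots,\xi^5$ be the vectors $(e_i\pm e_k)/\sqrt2$, $i<k$. The tensors $\xi\otimes\xi$ form a basis of the symmetric matrices, so that
\[
A=\sum_\xi\ell_\xi(A)\,\xi\otimes\xi,\qquad \ell_\xi\text{ linear},\qquad \ell_\xi(\Id)=1/2 .
\]
Complete each $\xi$ to an orthonormal frame $(\xi',\xi'',\xi)$.

A field belonging to a jet of generation $j$ is a function of time and of
\[
(x,y_1,\dots,y_j)\in\MM_j=\T^3\times(\T^2)^j .
\]
Each $\T^2$ carries the normalized measure, and $\langle\cdot\rangle$ denotes the average in $y_j$. The jet comes with directions $\xi_1,\dots,\xi_j$ and a small cube $Q$ with centre $x_Q$. If $f$ is compactly supported in $x\in\operatorname{int}Q$, we define $f^\sharp$ on $\T^3$ by substituting
\[
y_i=h_i^{-1}\big((x-x_Q)\cdot\xi_i',\ (x-x_Q)\cdot\xi_i''\big).
\]
On $\MM_j$, the symbols $\nabla,\dv,\Delta$ refer to the total gradient $\nabla_x+\sum_ih_i^{-1}(\xi_i'\partial_{y_{i,1}}+\xi_i''\partial_{y_{i,2}})$. Thus $(\nabla f)^\sharp=\nabla f^\sharp$.

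Let $D$ stand for the normalized derivatives $\Lambda_1^{-1}\partial_x$ and $r_i\partial_{y_i}$. We call $f$ \emph{tame} if there is an exponent $C$, independent of $\alpha$, such that $\|D^\alpha f\|_{L^\infty}\la M^C$ for all $\alpha$. No regularity in time is included in this definition.

\begin{lemma}\label{tame}
Let $f$ be tame on $\MM_j$.
\begin{enumerate}
\item[(a)] Let $\|\cdot\|$ be a norm which is invariant under translations of $\MM_j$ and bounded by a power of $M$ times the supremum norm. If $\|f\|\la M^\delta$ for some $\delta\in\mathbb R$, then $\|D^\alpha f\|\la M^\delta$ for all $\alpha$.
\item[(b)] If $f$ is compactly supported in $x\in\operatorname{int}Q$, then $\int_{\T^3}f^\sharp=\int_{\MM_j}f+O(M^{-k})$ for every $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Landau--Kolmogorov inequality $\|Df\|\lesssim_k\|f\|^{1-1/k}\|D^kf\|^{1/k}$ with $k$ large, applied repeatedly.

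For (b), suppose first that $\langle f\rangle=0$. Put $g=h_j\nabla_{y_j}\Delta_{y_j}^{-1}f$, viewed as a vector field orthogonal to $\xi_j$. Then $f=\dv g+f_1$, where $-f_1$ is the part of $\dv g$ involving derivatives on $\MM_{j-1}$. So $f_1$ again has zero average, and it is smaller than $f$ by the factor $h_j\Lambda_j=\kappa_j^{-4}$. Since $\int(\dv g)^\sharp=0$, iteration gives $\int f^\sharp=O(M^{-k})$. In general, apply this to $f-\langle f\rangle$ and use induction on $j$.
\end{proof}

From now on, an operator estimate $\|\mathcal Af\|\la K\|f\|$ has the following meaning: if $f$ is tame and $\|f\|\la M^\delta$, then $\mathcal Af$ is tame and $\|\mathcal Af\|\la KM^\delta$. By (a), each $D$ is bounded in this sense.

Frequencies in $y_j$ above $M^\epsilon/r_j$ contribute less than any power of $M$ to a tame function, and only $O(\log M)$ dyadic blocks lie below. Hence smooth homogeneous multipliers of degree at most $0$ are bounded on $L^p_{y_j}$ for all $1\le p\le\infty$. Bernstein's inequality also holds, with frequency $1/r_j$. The same remarks apply on $\MM_0=\T^3$, with frequency $\Lambda_1$.

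\subsection{Linear estimates in a cell}
In the rest of this section we fix $j$ and drop it from the notation. We use \emph{cell units}: velocities are multiplied by $h$, stresses by $h^2$, and time is measured from the launch in units of $h^2$. Thus $t\in[0,L]$.

We call $y=y_j$ the fast variable and the variables of $\MM_{j-1}$ slow. The gradient becomes $\nabla_y+\nabla_{\rm s}$. Here $\nabla_y$ is orthogonal to $\xi=\xi_j$, and $\nabla_{\rm s}$ is a combination of slow derivatives $D$ with coefficients $O(\kappa^{-4})$.

On functions with $\langle f\rangle=0$ define
\[
\Delta_N^{-1}=\sum_{k=0}^N\big(-\Delta_y^{-1}(\Delta-\Delta_y)\big)^k\Delta_y^{-1},\qquad
\PP_N=\Id-\nabla\Delta_N^{-1}\dv,\qquad \PP_0=\Id-\nabla_y\Delta_y^{-1}\dv_y ,
\]
and
\[
\mathcal Q=\PP_N\dv-\PP_0\dv_y,\qquad \HH f(t)=\int_0^te^{(t-t')\Delta_y}f(t')\,dt' .
\]
Whenever one of these operators, or $\PP_N\dv$, is applied to a function, the average $\langle\cdot\rangle$ is removed first. All of them are local in the slow variables. Note that $\PP_Nf-f$ is a gradient, and that $\dv\PP_Nf=O(\kappa^{-4N})$ relative to $\dv f$.

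Write a velocity as $w=u+W\xi$ with $u\perp\xi$, and split symmetric tensors into the corresponding blocks. Let $|f|_p$ be the supremum over the slow variables of the $L^p_y$ norm, and put $\tau=t+\sigma^2$. Define
\begin{gather*}
\|u\|_\perp=\sup_te^{t/2}|u|_2,\qquad \|W\|_\parallel=\sup_te^{t/2}\big(|W|_1+\tau|W|_\infty\big),\qquad \|w\|_X=\|u\|_\perp+\|W\|_\parallel,\\
\|A\|_Y=\sup_te^{t/2}\big(|A_{\perp\perp}|_1+\tau^{1/2}|A_{\perp\parallel}|_1+\tau|A_{\perp\parallel}|_2+\tau|A_{\parallel\parallel}|_1\big).
\end{gather*}
Since $\tau\la1$, H\"older's inequality gives
\begin{equation}\label{prod}
|w|_2\la\tau^{-1/2}\|w\|_X,\quad \|w\otimes\tilde w+\tilde w\otimes w\|_Y\lesssim\|w\|_X\|\tilde w\|_X,\quad \|V\otimes w+w\otimes V\|_Y\la\|V\|_{L^\infty}\|w\|_X .
\end{equation}

\begin{lemma}\label{lin}
We have
\[
\|\HH\PP_0\dv_yA\|_X\la\|A\|_Y,\qquad \|\HH\mathcal QA\|_X\la\kappa^{-4}\|A\|_Y,\qquad \|\HH(\Delta-\Delta_y)w\|_X\la\kappa^{-4}\|w\|_X .
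\]
\end{lemma}

\begin{proof}
Let $\mathsf m$ be a smooth multiplier in $y$, homogeneous of degree $k$, and let $p\le\tilde p$. Summing over dyadic blocks gives, for $\langle f\rangle=0$,
\[
|\mathsf m\,e^{t\Delta_y}f|_{\tilde p}\lesssim\log(2+1/t)\,t^{-\theta}e^{-3t/4}|f|_p,\qquad \theta=\max\{0,\ k/2+1/p-1/\tilde p\}.
\]
Suppose that $|f|_p\la e^{-t/2}\tau^{-\theta'}$ and that $\theta,\theta'\in[0,1]$. Then
\begin{equation}\label{duh}
|\HH\mathsf mf|_{\tilde p}\la e^{-t/2}\tau^{1-\theta-\theta'} .
\end{equation}
Indeed, by tameness we may discard the range $t-t'\le M^{-C}$ of the integral, for $C$ large. The remaining integral loses at most logarithms.

The operator $\PP_0\dv_y$ sends $A_{\perp\perp}$ to the transverse component, and \eqref{duh} applies from $L^1$ to $L^2$ with $(\theta,\theta')=(1,0)$. It sends $A_{\perp\parallel}$ to the axial component. There we use $(\frac12,\frac12)$ from $L^1$ to $L^1$, and $(1,1)$ from $L^2$ to $L^\infty$. It annihilates $A_{\parallel\parallel}$.

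The operator $\mathcal Q$ is a finite sum of terms, each consisting of $k\ge1$ slow derivatives and a multiplier of degree $1-k\le0$. Every term gains $\kappa^{-4}$. All blocks of $A$ are bounded in $L^1$ with $\theta'=1$. This gives the axial estimates, with $\theta=0$ into $L^1$ and $\theta\le1$ into $L^\infty$. For the transverse estimate, the blocks $A_{\perp\perp}$ and $A_{\perp\parallel}$ allow $\theta'=\frac12$, and $\theta\le\frac12$. For the last block, note that $\dv(f\xi\otimes\xi)=(\xi\cdot\nabla_{\rm s}f)\xi$ is axial. So $A_{\parallel\parallel}$ reaches the transverse component only through terms with $k\ge2$, for which $(\theta,\theta')=(0,1)$.

Finally, $\Delta-\Delta_y=2\nabla_{\rm s}\cdot\nabla_y+\Delta_{\rm s}$ acts componentwise, and \eqref{duh} applies with $p=\tilde p$ and $\theta\le\frac12$.
\end{proof}

\subsection{Stirred jets}
In this subsection $\partial_1,\partial_2$ are derivatives in $y$, and $(\rho,\phi)$ are polar coordinates in $y$. Choose three smooth functions:
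\begin{itemize}
\item $\eta$, supported in $(0,3)$ and equal to $1$ on $[1,2]$;
\item $\omega$, supported in $[r/2,3\sigma]$ and equal to $1$ on $[r,2\sigma]$, with $|\omega^{(k)}(\rho)|\lesssim\rho^{-k}$;
\item $\vartheta$, odd and $\pi$-periodic, with $\vartheta(\phi)=-\phi$ for $|\phi|\le\pi/4$.
\end{itemize}
With $\nu=1/\log M$, define the transverse flow
\[
u_*=(-\partial_2\psi,\partial_1\psi),\qquad \psi=4\nu^{-1}\eta(t/\sigma^2)\,\omega(\rho)\,\vartheta(\phi).
\]
Then $|D^\alpha u_*|\la(\rho+r)^{-1}$, and $\psi$ is odd in the first coordinate. For $\sigma^2\le t\le2\sigma^2$ we have
\[
u_*=4\nu^{-1}y/|y|^2\qquad\text{on }\{r\le\rho\le2\sigma,\ |\phi|\le\pi/4\}.
\]

Let $U=\tilde\chi u_*$, where $\tilde\chi$ is a function of the slow variables with $|D^\alpha\tilde\chi|\lesssim1$. We record a stress which maintains $U$. By oddness, $\psi=\partial_1\Psi$ for a function $\Psi$ supported in $\{\rho\le3\sigma\}$, and $|\partial_2\Psi|\la1$. The symmetric matrix $A_*$ with rows $(-2\partial_2\Psi,\psi)$ and $(\psi,0)$ satisfies $\dv_yA_*=u_*$. Hence $F_*=\tilde\chi(\partial_tA_*-\nabla_yu_*-\nabla_yu_*^T)+U\otimes U$ is tame, is supported in $\{\rho\le3\sigma,\ t\le3\sigma^2\}$, and obeys
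\begin{equation}\label{Fstar}
(\partial_t-\Delta_y)U=\dv_y(F_*-U\otimes U),\qquad |F_*|\la(\rho+r)^{-2}.
\end{equation}

The drift $U$ is not small, so we include it in the linear operator. Given $W^0$ with $\langle W^0\rangle=0$, let $W=\mathcal TW^0$ be the solution of $W=W^0-\HH\dv_y(UW)$.

\begin{lemma}\label{drift}
We have $\|\mathcal TW^0\|_\parallel\la\|W^0\|_\parallel$.
\end{lemma}

\begin{proof}
Normalize $\|W^0\|_\parallel\la1$. The difference $B=W-W^0$ vanishes at $t=0$ and solves
\[
\partial_tB+U\cdot\nabla_yB-\Delta_yB=\dv_yf,\qquad f=-UW^0 .
\]
Let $p\ge4$ be even, let $p_1>2$, and multiply by $B^{p-1}$. The drift drops out, because $\dv_yU=0$. With $g=|B|^{p/2}$, H\"older's inequality and the Sobolev embedding on $\T^2$ give
\[
\frac{d}{dt}\|g\|_{L^2}^2+c_p\|\nabla_yg\|_{L^2}^2\lesssim\int|f|^2|B|^{p-2}\lesssim|f|_{p_1}^2\|g\|_{H^1}^{2-4/p}.
\]
By the inequalities of Young and Gr\"onwall, $|B|_p\lesssim_{p,p_1}\sup_t|f|_{p_1}$ for $t\le3\sigma^2$.

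The function $D^\alpha B$ solves an equation of the same form. Its source is $D^\alpha f$ plus multiples of $D^{\alpha'}U\,D^{\alpha-\alpha'}B$ with $\alpha'\ne0$. For $p_2\ge2$ we have $|D^{\alpha'}U|_{p_2}\la r^{2/p_2-1}$. So, if $p$ is large and $p_1$ is close to $2$, each step of an induction on $|\alpha|$ loses an arbitrarily small power of $M$. The Sobolev embedding at scale $r$ loses only $r^{-2/p}$. Since $|D^\alpha W^0|_\infty\la\sigma^{-2}$, we conclude that $|D^\alpha B|_\infty\la\sigma^{-2}$ for $t\le3\sigma^2$.

It follows that $|UW|_1\la\sigma^{-2}|U|_1\la\sigma^{-1}$. The identity $B=-\HH\dv_y(UW)$ then gives $|B|_1\la1$ for $t\le3\sigma^2$. At later times $B$ is a solution of the heat equation with zero average, and these $L^1$ and $L^\infty$ bounds imply $\|B\|_\parallel\la1$.
\end{proof}

Fix a smooth nonincreasing function $\varphi_0$ which is constant on $[0,1]$, has $\varphi_0'<0$ on $(1,4)$, and vanishes on $[4,\infty)$. Put $F_0=-r^{-2}\varphi_0(\rho/r)\mathbf 1_{[\sigma^2,2\sigma^2]}(t)$. The \emph{jet profile} $W_*(t,y)$ is the solution of
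\begin{equation}\label{Wstar}
\partial_tW_*+u_*\cdot\nabla_yW_*-\Delta_yW_*=\partial_1F_0,\qquad W_*(0)=0 .
\end{equation}
The lower bound in the next lemma is where the stirring is used.

\begin{lemma}\label{profile}
We have $\|W_*\|_\parallel\la\kappa^{-1}$, and $c:=\int_0^L\langle W_*^2\rangle\,dt$ satisfies $\kappa^{-2}\la c\la\kappa^{-2}$.
\end{lemma}

\begin{proof}
Since $\sigma^2/r=\kappa^{-1}$,
\begin{equation}\label{source}
\|F_0(\xi'\otimes\xi+\xi\otimes\xi')\|_Y\lesssim\sigma+\sigma^2/r\lesssim\kappa^{-1}.
\end{equation}
The upper bounds follow from Lemma~\ref{lin}, Lemma~\ref{drift} with $\tilde\chi=1$, and \eqref{prod}.

By symmetry, $W_*$ is odd in the first coordinate. On the strip where this coordinate lies in $(0,\pi)$ we have $\partial_1F_0\ge0$. So $W_*\ge0$ there, by the maximum principle. Consider
\[
\zeta_0=\big((\rho/r)^\nu-1\big)_+\cos(2\phi)\,\mathbf 1_{\{|\phi|\le\pi/4\}} .
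\]
For $\rho\le2\sigma$ we have $\zeta_0\lesssim1$, by the choice of $\nu$. For $\sigma^2\le t\le2\sigma^2$, at points of $\{\rho\le2\sigma\}$ where $\zeta_0>0$,
\[
\Delta_y\zeta_0+u_*\cdot\nabla_y\zeta_0=\rho^{-2}\big[(\nu^2+4)(\rho/r)^\nu-4((\rho/r)^\nu-1)\big]\cos2\phi\ge0 .
\]
The boundary of $\{\zeta_0>0\}$ contributes a nonnegative measure to $\Delta_y\zeta_0$.

Let $\zeta$ be $\zeta_0$ times a radial cutoff at scale $\sigma$, equal to $1$ for $\rho\le\sigma$ and to $0$ for $\rho\ge2\sigma$. For these times $\int\zeta\,\partial_1F_0\gtrsim\nu/r$, and $W_*\ge0$ on the support of $\zeta$. Therefore
\[
\frac d{dt}\int W_*\zeta\ \ge\ \frac{\nu}{Cr}-\frac{C}{\nu\sigma^2}\int_{\rho\le2\sigma}|W_*| .
\]
We have $W_*(\sigma^2)=0$. Integrate from $\sigma^2$ to $t$, and average over $t\in[\frac32\sigma^2,2\sigma^2]$. By the Cauchy--Schwarz inequality,
\[
\nu\kappa^{-1}\lesssim\frac1{\nu\sigma^2}\int_{\sigma^2}^{2\sigma^2}\!\!\int_{\rho\le2\sigma}|W_*|\lesssim\nu^{-1}c^{1/2}.\qedhere
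\]
\end{proof}

\subsection{Concentration on cores}
The stress $F_*$ is spread over a disc of radius $3\sigma$. We replace it by a stress supported on a much smaller set.

Cover $\{10\kappa^4r\le\rho\le3\sigma\}$ by non-overlapping squares $\mathsf q$ whose sides satisfy $d_{\mathsf q}\ge2r$ and $d_{\mathsf q}\simeq\kappa^{-4}\rho$ on $\mathsf q$. There are $\la\kappa^8$ of them. Let $\varphi_{\mathsf q}\ge0$ be a standard bump of integral one and radius $r$ at the centre of $\mathsf q$. Let $\omega_1$ be a standard radial cutoff, equal to $1$ for $\rho\le10\kappa^4r$ and to $0$ for $\rho\ge20\kappa^4r$. For transverse symmetric tensors $F$ supported in $\{\rho\le3\sigma,\ t\le3\sigma^2\}$, define
\[
\mathcal CF=\omega_1F+\sum_{\mathsf q}\varphi_{\mathsf q}\int_{\mathsf q}(1-\omega_1)F\,dy,\qquad \|F\|_*=\sup_t|(\rho+r)F|_2 .
\]
The \emph{core set} $\mathcal O=\mathcal O_j$ is the union of $\{\rho\le20\kappa^4r\}$ and the supports of the $\varphi_{\mathsf q}$. It contains the supports of $\mathcal CF$ and $F_0$. Its $(3J+3)r$-neighbourhood $\mathcal O^*$ has area $\la\kappa^8r^2$.

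\begin{lemma}\label{cores}
\begin{enumerate}
\item[(a)] We have $|\mathcal CF|_1\la\|F\|_*$ and $\|\HH\PP_0\dv_y(\mathcal CF-F)\|_\perp\la\kappa^{-4}\|F\|_*$.
\item[(b)] Let $E$ and $G$ be symmetric tensors supported in $\{y\in\mathcal O^*,\ t\le3\sigma^2\}$. Assume that $E,G,\partial_tG$ are tame and that $G(0)=0$. Then
\[
\|\HH\PP_N\dv(E+\partial_tG)\|_X\la\kappa^8\big(r^2\|E\|_{L^\infty}+\|G\|_{L^\infty}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First, $|\mathcal CF|_1\le|F|_1\la\|F\|_*$ by the Cauchy--Schwarz inequality. Next, let $\zeta\in H^1(\T^2)$. Poincar\'e's inequality on concentric dyadic squares gives
\[
\Big\|\zeta-\int\varphi_{\mathsf q}\zeta\Big\|_{L^2(\mathsf q)}\lesssim d_{\mathsf q}\log(1/r)\,\|\nabla\zeta\|_{L^2(\mathsf q)} .
\]
Consequently
\[
\Big|\int(F-\mathcal CF)\zeta\Big|\le\sum_{\mathsf q}\int_{\mathsf q}|F|\,\Big|\zeta-\int\varphi_{\mathsf q}\zeta\Big|\la\kappa^{-4}\|F\|_*\|\nabla\zeta\|_{L^2}.
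\]
Thus $\big||\nabla_y|^{-1}(F-\mathcal CF)\big|_2\la\kappa^{-4}\|F\|_*$. Now apply \eqref{duh} with a multiplier of degree $2$ and $p=\tilde p=2$.

(b) The support assumption gives $\|E\|_Y\la\kappa^8r^2\|E\|_{L^\infty}$, so Lemma~\ref{lin} handles $E$. For $G$, integrate by parts in time:
\[
\HH\PP_N\dv\partial_tG=\PP_N\dv G+\HH\PP_N\dv\Delta_yG .
\]
The last term is handled like $E$, since $\|\Delta_yG\|_{L^\infty}\la r^{-2}\|G\|_{L^\infty}$. For the first term, every component of $\dv G$ satisfies
\[
|\dv G|_1+|\dv G|_2+\sigma^2|\dv G|_\infty\la\kappa^8\|G\|_{L^\infty},
\]
and $\PP_N$ is bounded on each $L^p_y$.
\end{proof}

\section{Cascade step: the perturbation}\label{pert}

Let $(v,R)$ be as in Proposition~\ref{iter}. The set $\mathcal B$ has at most $TM$ components, and we treat them separately. Let $I$ be one of them. Let $I'$ be $I$ with an interval of length $M^{-20}$ removed at each end, so that $R=0$ on $I\setminus I'$.

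\subsection{The schedule of the jets}
Let a subscript $\lambda$ denote mollification in space at scale $\lambda^{-1}$. Then
\[
\bar v=v_\lambda,\qquad \bar R=R_\lambda+v_\lambda\otimes v_\lambda-(v\otimes v)_\lambda
\]
is a tame Reynolds pair, with
\[
\|\bar v\|_{L^\infty}+\|\bar R\|_{L^\infty}\lesssim M,\qquad \|\bar v-v\|_{L^\infty}\lesssim M\lambda^{-1},\qquad \|\bar R-R_\lambda\|_{L^\infty}\lesssim M^2\lambda^{-2}.
\]
Divide $\T^3$ into equal cubes $Q$ of side $H$, where $\Lambda_1H^3\simeq\kappa_1^{-1/2}$. Let $\varphi_Q\ge0$ be a standard bump of integral one and radius $\Lambda_1^{-1}$ at $x_Q$. The stress demanded from the first generation is
\begin{equation}\label{S0}
S_\varnothing=\mathbf 1_{I'}(t)\sum_Q\varphi_Q\int_Q\bar R\,dx,\qquad \|S_\varnothing\|_{L^\infty}\lesssim M\kappa_1^{-1/2}\Lambda_1^2 .
\end{equation}

The jets form a tree with root $\varnothing$. A jet $\fa$ of generation $j$ has a cube $Q$, a direction $\xi$, a period $\Pi$, a number $\mu>0$ and a launch time $t_\fa$. Its \emph{lifetime} is $[t_\fa,t_\fa+Lh_j^2]$ and its \emph{pulse} is $[t_\fa,t_\fa+3\sigma_j^2h_j^2]$. Its phases $y_1,\dots,y_j$ are formed with the directions of its ancestors and its own.

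\emph{First generation.} Divide $I'$ into equal periods $\Pi$ of length between $\Theta_1$ and $2\Theta_1$. With a large absolute constant $C_0$, put
\begin{equation}\label{mu}
\mu(Q,\Pi)=C_0\Lambda_1^3\int_\Pi\int_Q\big(|\bar R|+M^{-1}\big),\qquad M^{-1}\kappa_1^{-7/2}\lesssim\mu\lesssim M\kappa_1^{-7/2}.
\end{equation}
Let $n=\lceil\kappa_1^5\lambda^4\rceil$, so that $\Theta_1/n\simeq\sigma_1^2h_1^2$. For each $\Pi$, list the cubes in order of decreasing $\mu$. The \emph{class} $m\in\{0,\dots,n-1\}$ of a cube is its position in the list modulo $n$.

Each class contains $\lesssim\Lambda_1\lambda^{-4}$ cubes. The sum of $\mu$ over a class is at most the largest term plus $1/n$ times the total. Since $nM^2H^3\le1$, this gives
\begin{equation}\label{class}
\sum_{Q\text{ in a class}}\Lambda_1^{-3}\mu(Q,\Pi)\lesssim\frac{\Theta_1}n\big(\|R\|_{L^\infty L^1}+M^{-1}\big).
\end{equation}
For each $Q$, $\Pi$ and $i\in\{0,\dots,5\}$, we launch a jet with direction $\xi^i$ at time $\inf\Pi+(i+m/n)|\Pi|/7$.

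\emph{Later generations.} For $j<J$, divide the pulse of each jet of generation $j$ into equal periods $\Pi$ of length between $\Theta_{j+1}$ and $2\Theta_{j+1}$. In each period launch six children, with directions $\xi^i$, at the times $\inf\Pi+i|\Pi|/7$. They have the cube of their parent, and $\mu=\kappa_{j+1}^{-2}$. By \eqref{par},
\begin{equation}\label{children}
\text{a jet of generation $j$ has}\ \lesssim\sigma_j^{-2}\kappa_{j+1}^3\ \text{children}.
\end{equation}
Since $Lh_j^2\ll\Theta_j$, each lifetime lies inside the corresponding period. Two distinct jets with the same cube have disjoint lifetimes, unless one is an ancestor of the other.

\emph{Cutoffs.} For a given cube and $1\le j\le J+1$, define
\[
K_j(\varsigma)=\big\{|x-x_Q|\le\varsigma\Lambda_1^{-1},\ \operatorname{dist}(y_i,\mathcal O_i)\le\varsigma r_i\text{ for }i<j\big\}\subset\MM_{j-1},\qquad K_j^*=K_j(3J+3).
\]
Let $\chi_j$ equal $1$ on $K_j(3j)$ and be supported in $K_j(3j+1)$. Let $\tilde\chi_j$ equal $1$ on $K_j(3j+1)$ and be supported in $K_j(3j+2)$. We take both with values in $[0,1]$ and with all derivatives $D^\alpha$ bounded. From $\Lambda_{i+1}r_i=\kappa_i^4\Lambda_i$ we obtain
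\begin{equation}\label{vol}
\Lambda_j^2|K_j^*|\la\Lambda_1^{-1}\prod_{i<j}\kappa_i^{16}\le\Lambda_1^{-1}\kappa_J^{17}.
\end{equation}

\subsection{The definition of the velocity increment}
On $I\times\T^3$ we use the Morrey norms (compare \cite{Ka})
\[
\|z\|_{\Mo}=\sup_{t,x,\ \rho\le\pi}\rho^{-1/2}\|z(t)\|_{L^2(B_\rho(x))},\qquad \|A\|_{\Mo'}=\sup_{t,x,\ \rho\le\pi}\rho^{-1}\|A(t)\|_{L^1(B_\rho(x))}.
\]
The unknown $Z$ consists of a field $z=\PP z$ on $I\times\T^3$ and, for each jet $\fa$, a correction $w'_\fa=u'_\fa+W'_\fa\xi$. If $\fa$ has generation $j$, then $w'_\fa$ is defined on the lifetime of $\fa$, is supported in $K_j^*\times\T^2$, and has $\langle w_\fa'\rangle=0$. We call $Z$ \emph{admissible} if all its components are tame and
\[
\|Z\|:=\max\big\{M^{25}\|z\|_{\Mo},\ \max_\fa\kappa_j^3\|w'_\fa\|_X\big\}\la1 .
\]

Given $Z$, we first go down the tree. Let $\fa$ have generation $j$ and parent $\fp$. Its amplitude is the following function of the slow variables:
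\begin{equation}\label{amp}
a_\fa=\chi_j\,c_j^{-1/2}\Big[\ell_\xi\Big(\mu\,\Id-\int_\Pi S_\fp\,dt\Big)\Big]^{1/2}.
\end{equation}
Here $c_j$ is the constant of Lemma~\ref{profile}. The time integral of a stress has the same value in physical units and in cell units. In cell units, with $U=\tilde\chi_ju_*$, we set
\begin{equation}\label{defs}
\begin{gathered}
w_\fa=U+a_\fa W_*\xi+w'_\fa,\qquad F_\fa=F_*+U\otimes u'_\fa+u'_\fa\otimes U,\\
S_\fa=\mathcal CF_\fa+a_\fa F_0\,(\xi'\otimes\xi+\xi\otimes\xi').
\end{gathered}
\end{equation}
The tensor $S_\fa$ is the stress which $\fa$ demands from its children. It is supported in the pulse of $\fa$ and in $K_{j+1}(3j+3)$, where $\chi_{j+1}=1$. The terms containing $u'_\fa$ are the feedback.

Next we go up the tree and define the stress which is actually supplied. In physical units, put
\begin{equation}\label{supplied}
\widetilde S_\fa=S_\fa\ \text{ in generation }J,\qquad
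\Gamma_\fa=\big\langle w_\fa\otimes w_\fa-\widetilde S_\fa\big\rangle,\qquad
\widetilde S_\fp=-\sum_{\fa\text{ child of }\fp}\Gamma_\fa .
\end{equation}
Each $\Gamma_\fa$ is extended by zero outside the lifetime of $\fa$. Finally, the \emph{ambient velocity} $V_\fa$ is the sum of $\bar v+z$ and the velocities of the jets which are proper ancestors of $\fa$. It depends only on the slow variables.

\subsection{Estimates of the perturbation}
Every bound $\|f(Z)\|\la K$ in this subsection is asserted for admissible $Z$, and includes the following bound for differences:
\begin{equation}\label{lip}
\|Z-\tilde Z\|\la M^{-\delta},\ \ \delta\ge0\qquad\Longrightarrow\qquad\|f(Z)-f(\tilde Z)\|\la KM^{-\delta}.
\end{equation}
No separate proof of \eqref{lip} is needed. Quantities independent of $Z$ satisfy it trivially. It is preserved by sums, by products, and by the linear operators that we use. It is also preserved by the square root in \eqref{amp}, whose argument stays comparable to $\mu$.

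\begin{lemma}\label{sizes}
Let $\fa$ have generation $j$. Then $a_\fa$ is well defined and tame, and $\|a_\fa\|_{L^\infty}\la\kappa_j\mu^{1/2}\le1$. In cell units,
\[
\|w_\fa\|_X+\|F_\fa\|_*+\|S_\fa\|_Y\la1,\qquad\|w_\fa\cdot\xi\|_\parallel\la\kappa_j^{-1},\qquad \|V_\fa\|_{L^\infty}\la\kappa_j^{-4}.
\]
In physical units, $\|w_\fa\|_{L^\infty}\la\Lambda_{j+1}$ and $\|S_\fa\|_{L^\infty}\la\Lambda_{j+1}^2$.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=1$, the choice of $C_0$ gives $|\ell_\xi(\int_\Pi S_\varnothing)|\le\mu/4$ on $Q$. For $j\ge2$, the inductive hypothesis gives $|\int_\Pi S_\fp|\la\Theta_j\Lambda_j^2=\kappa_j^{-1}\mu$. In both cases all derivatives $D^\alpha$ of $\mu^{-1}\int_\Pi S_\fp$ are $\la1$ on the support of $\chi_j$. The claims on $a_\fa$ follow, using the lower bound in Lemma~\ref{profile}.

The bounds on $w_\fa$, $F_\fa$ and $S_\fa$ in cell units follow from $|U|\la(\rho+r)^{-1}$, from \eqref{Fstar} and \eqref{source}, and from Lemmas~\ref{profile} and~\ref{cores}(a). Bernstein's inequality, together with $\kappa^{-1}\sigma^{-2}=r^{-1}$, then gives $|w_\fa|_\infty\la r^{-1}$ and $|S_\fa|_\infty\la r^{-2}$. These are the stated physical bounds.

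Lastly, $\|z\|_{L^\infty}\la\Lambda_1\|z\|_{\Mo}$. So $\|V_\fa\|_{L^\infty}\la\Lambda_j$ in physical units, which is $\kappa_j^{-4}$ in cell units.
\end{proof}

\begin{lemma}\label{supply}
Let $\fp$ be the root or a jet, and let its children have generation $j$. In physical units,
\[
\widetilde S_\fp=S_\fp+\varpi_\fp\Id+E_\fp+\partial_tG_\fp,\qquad \|E_\fp\|_{L^\infty}\la\kappa_j^{-1}\Lambda_j^2,\qquad\|G_\fp\|_{L^\infty}\la\kappa_j^{-2},
\]
where $\varpi_\fp$ is a scalar. The tensors $E_\fp$ and $G_\fp$ are supported in $K_j^*$ and in the pulse of $\fp$, and $G_\fp$ vanishes at the endpoints of every period. For the root, read $I'$ for the pulse and take the union of the sets $K_1^*$ over all cubes.
\end{lemma}

\begin{proof}
We claim that every jet $\fa$ of generation $j$ satisfies, in cell units,
\begin{equation}\label{Gamma}
\Gamma_\fa=a_\fa^2\langle W_*^2\rangle\,\xi\otimes\xi+\Gamma'_\fa,\qquad\int\|\Gamma'_\fa\|_{L^\infty}\,dt\la\kappa_j^{-4}.
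\end{equation}
In particular $\int\|\Gamma_\fa\|_{L^\infty}dt\la\kappa_j^{-2}$.

Since $U$ vanishes for $t\ge3\sigma^2$, we have $|U|_2\la\sigma\tau^{-1/2}$. With \eqref{prod} this gives
\begin{equation}\label{L2}
|W_*|_2\la\kappa^{-1}\tau^{-1/2},\qquad|U+w'_\fa|_2\la\kappa^{-3}\tau^{-1/2}.
\end{equation}
As $\int_0^Ldt/\tau\la1$, the contribution of $\langle w_\fa\otimes w_\fa\rangle$ is as claimed.

It remains to bound $\int|\widetilde S_\fa|_1\,dt$. In generation $J$ this is $\la\sigma^2$, by Lemma~\ref{sizes}. For $j<J$ we use downward induction. The tensor $\widetilde S_\fa$ is supported where $y\in\mathcal O^*$. By \eqref{children} and \eqref{Gamma} for the children,
\[
\int|\widetilde S_\fa|_1\,dt\la\kappa_j^8r_j^2\cdot\sigma_j^{-2}\kappa_{j+1}^3\le\kappa_J^{13}\sigma_j^2\le\kappa_j^{-4}.
\]
This proves \eqref{Gamma}.

Now fix a period $\Pi$ and a cube, and sum over the six corresponding children of $\fp$. Since $\chi_j=1$ on the support of $S_\fp$, the definition \eqref{amp} gives
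\[
\int_\Pi\widetilde S_\fp\,dt=\int_\Pi S_\fp\,dt-\chi_j^2\mu\,\Id-\sum_\fa\int\Gamma'_\fa\,dt .
\]
On $\Pi$ we therefore set
\[
\varpi_\fp=-\frac{\chi_j^2\mu}{|\Pi|},\qquad E_\fp=-\frac1{|\Pi|}\sum_\fa\int\Gamma'_\fa\,dt,\qquad G_\fp(t)=\int_{\inf\Pi}^t\big(\widetilde S_\fp-S_\fp-\varpi_\fp\Id-E_\fp\big).
\]
Then $G_\fp$ vanishes at both ends of $\Pi$. The bounds follow from \eqref{Gamma}, from $|\Pi|\simeq\kappa_j^{-3}\Lambda_j^{-2}$, and from $\|S_\fp\|_{L^\infty}\la\Lambda_j^2$.
\end{proof}

For jets of generation $J$ we set $\varpi=0$ and $E=G=0$. To prevent growth of $z$ we introduce the damping
\[
\gamma=M^{20}\mathbf 1_{\mathcal J},\qquad\mathcal J=\bigcup_{k\in\mathbb Z}\big[kM^{-4},\,kM^{-4}+M^{-20}\big].
\]
It will become part of the new stress. We wish to solve, with zero initial data,
\begin{gather}
(\partial_t-\Delta+\gamma)z=-\PP\dv\big(\bar v\otimes z+z\otimes\bar v+z\otimes z+\bar R-\widetilde S_\varnothing\big),\label{root}\\
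(\partial_t-\Delta)w=-\PP_N\dv\big(V\otimes w+w\otimes V+w\otimes w-S-E-\partial_tG\big).\label{jet}
\end{gather}
Equation \eqref{jet} is imposed for each jet, in its cell units, and the index $\fa$ is omitted. Write $w=u+W\xi$ and
\[
g=g_\perp+g_\parallel\xi=(\Delta-\Delta_y)w-\mathcal Q(w\otimes w-S)-\PP_N\dv\big(V\otimes w+w\otimes V-E-\partial_tG\big).
\]
Then \eqref{jet} reads $(\partial_t-\Delta_y)w=g-\PP_0\dv_y(w\otimes w-S)$. We subtract \eqref{Fstar} and $a$ times \eqref{Wstar}, noting that $U=u_*$ on the support of $a$. By \eqref{defs}, equation \eqref{jet} is equivalent to
\begin{equation}\label{corr}
\begin{aligned}
(\partial_t-\Delta_y)u'&=\PP_0\dv_y(\mathcal CF-F-u'\otimes u')+g_\perp,\\
(\partial_t+U\cdot\nabla_y-\Delta_y)W'&=-\dv_y(u'W)+g_\parallel .
\end{aligned}
\end{equation}
Let $\mathcal F(Z)$ be the solution of the linear problem obtained by evaluating the right sides of \eqref{root} and \eqref{corr} at $Z$.

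\begin{proposition}\label{contract}
If $Z$ is admissible, then so is $\mathcal F(Z)$. Moreover $\|\mathcal F(Z)\|\la M^{-1}$, together with the corresponding bound \eqref{lip}.
\end{proposition}

\begin{proof}
Denote the components of $\mathcal F(Z)$ by $z^+$ and $u^++W^+\xi$. Tameness, supports and zero averages are preserved by all the operators involved.

\emph{The jets.} By \eqref{prod} and Lemmas~\ref{lin} and~\ref{sizes}, the terms of $\HH g$ which do not contain $E$ or $G$ have $X$-norm $\la\kappa^{-4}$. In cell units, Lemma~\ref{supply} gives
\[
r^2\|E\|_{L^\infty}+\|G\|_{L^\infty}\la\kappa_{j+1}^{-1}=\kappa^{-20}.
\]
By Lemma~\ref{cores}(b) the remaining terms are $\la\kappa^{-12}$. So $\|\HH g\|_X\la\kappa^{-4}$. Lemmas~\ref{cores}(a) and~\ref{lin} now give
\[
\|u^+\|_\perp\la\kappa^{-4}\|F\|_*+\|u'\|_\perp^2+\kappa^{-4}\la\kappa^{-4}.
\]
Since $W^+=\mathcal T\HH(-\dv_y(u'W)+g_\parallel)$, Lemmas~\ref{lin} and~\ref{drift} give
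\[
\|W^+\|_\parallel\la\|u'\|_\perp\|W\|_\parallel+\kappa^{-4}\la\kappa^{-4}.
\]
This improves the admissible size $\kappa^{-3}$ by the factor $\kappa^{-1}\le M^{-1}$.

\emph{The root.} Write $\kappa=\kappa_1$ and $\Lambda=\Lambda_1$. The kernel $k_t$ of $e^{t\Delta}\PP\dv$ satisfies the Oseen bounds $|\nabla^ik_t(x)|\lesssim(\sqrt t+|x|)^{-4-i}$ for $t\le T$. Hence
\[
\|k_t*A\|_{L^\infty}\lesssim t^{-3/2}\|A\|_{\Mo'},\qquad\|k_t*A\|_{\Mo'}\lesssim t^{-1/2}\|A\|_{\Mo'}.
\]
Since $\|f\|_{\Mo}^2\le\|f\|_{L^\infty}\|f\|_{\Mo'}$, it follows that $\|k_t*A\|_{\Mo}\lesssim t^{-1}\|A\|_{\Mo'}$. Let $\HH_\gamma$ be the solution operator of $\partial_t-\Delta+\gamma$. Tameness disposes of the singularity at $t=0$, as in \eqref{duh}, and we get
\begin{equation}\label{mor}
\|\HH_\gamma\PP\dv A\|_{\Mo}\la\|A\|_{\Mo'}.
\end{equation}
Thus $z\otimes z$ contributes $\la M^{-50}$ to $\|z^+\|_{\Mo}$. Since $\exp(-\int_{t'}^t\gamma)\lesssim e^{-M^4(t-t')}$, the terms linear in $\bar v$ contribute
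\[
\lesssim\|\bar v\|_{L^\infty}\|z\|_{\Mo}\int_0^\infty t^{-1/2}e^{-M^4t}\,dt\la M^{-26}.
\]

For the remaining terms, use Lemma~\ref{supply} and $\PP\dv(\varpi\Id)=0$. Let $K$ be the union of the balls $K_1^*$. Counting balls gives
\[
\|\Lambda^2\mathbf 1_K\|_{\Mo'}\lesssim1+(\Lambda H^3)^{-1}\lesssim\kappa^{1/2}.
\]
So $E_\varnothing$ contributes $\la\kappa^{-1/2}$. The contribution of $\partial_tG_\varnothing$ is $\PP\dv G_\varnothing+\HH_\gamma\PP\dv(\Delta-\gamma)G_\varnothing$, whose norm is $\la\kappa^{-3/2}$.

Finally consider $A=\bar R-S_\varnothing$. At times in $I\setminus I'$ it is $O(M^2\lambda^{-2})$, and \eqref{mor} suffices. At times in $I'$ we claim that
\begin{equation}\label{osc}
\|k_t*A\|_{\Mo}\lesssim M\kappa^{-1/4}t^{-1}.
\end{equation}
If $t\ge H^2$, we use that $A$ has zero integral on each cube, and that $\int_Q|A|\lesssim MH^3$. The bound on $\nabla k_t$ gives $\|k_t*A\|_{L^\infty}\lesssim MHt^{-1}$, which implies \eqref{osc}.

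If $t\le H^2$, we separate the nearest bumps from the others and find
\[
\|k_t*A\|_{L^\infty}\lesssim MH^3\min\{t^{-2},\Lambda^3t^{-1/2}\}+Mt^{-1/2}\lesssim MH^3\Lambda\,t^{-3/2}\simeq M\kappa^{-1/2}t^{-3/2}.
\]
By \eqref{S0} we have $\|A\|_{\Mo'}\lesssim M$, so $\|k_t*A\|_{\Mo'}\lesssim Mt^{-1/2}$. The geometric mean of these two bounds is \eqref{osc}.

Hence $A$ contributes $\la M\kappa^{-1/4}=M^{-49}$. Altogether $\|z^+\|_{\Mo}\la M^{-26}$.
\end{proof}

\section{Gluing step: the Reynolds stress}\label{gluing}

\subsection{The approximate solution}
Let $Z^0=0$ and $Z^{k+1}=\mathcal F(Z^k)$. By Proposition~\ref{contract}, $\|Z^{k+1}-Z^k\|\la M^{-k-1}$. From now on all fields are evaluated at $Z=Z^{N+1}$.

We call a tame function \emph{negligible} if its supremum norm is $\la M^{C-N}$, where $C$ depends only on $s$. By Lemma~\ref{tame}(a), its derivatives of any fixed order are negligible too.

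The fields in \eqref{defs} and \eqref{supplied}, and those in Lemma~\ref{supply}, are bounded in $L^\infty$ by powers of $M$ depending only on $s$. They obey the corresponding bounds \eqref{lip}. The same therefore holds for the right sides of \eqref{root} and \eqref{corr}. These right sides change by a negligible amount when $Z^N$ is replaced by $Z^{N+1}$. So \eqref{root} and \eqref{jet} hold up to negligible errors.

Taking the divergence of \eqref{jet} shows that $(\partial_t-\Delta)\dv w_\fa$ is negligible. The semigroup $e^{t\Delta}$ on $\MM_j$ is an average of translations, and $w_\fa$ vanishes at launch. Hence $\dv w_\fa$ is negligible.

For cell times in $[L-1,L]$, the field $w_\fa$ is itself negligible, because $e^{-L/2}=M^{-N}$. We multiply it by a cutoff in time which decreases from $1$ to $0$ on this interval. We keep the notation $w_\fa$, and leave $\Gamma_\fa$ unchanged. Recall that $\PP_Nf-f$ and $\dv(\varpi\Id)$ are gradients, and that averages were removed in \eqref{jet}. In physical units, and for all times in $I$, we obtain
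\begin{equation}\label{jet2}
(\partial_t-\Delta)w_\fa+\dv\big(V_\fa\otimes w_\fa+w_\fa\otimes V_\fa+w_\fa\otimes w_\fa\big)+\nabla p_\fa=\dv\big(\widetilde S_\fa+\Gamma_\fa\big)+\text{negligible}.
\end{equation}

Now define
\[
\tilde v=\bar v+z+\PP\sum_\fa w_\fa^\sharp,\qquad\tilde R=-\gamma\,\RR z+\sum_{\fa\text{ of generation }J}S_\fa^\sharp .
\]
At each point of space-time, the jets which do not vanish belong to a single line of descent. In particular there are at most $J$ of them. The total number of jets is bounded by a power of $M$ depending only on $s$. The projection $\PP$ changes $\sum w_\fa^\sharp$ by a negligible amount, since the divergence of this sum is negligible, and so is its mean by Lemma~\ref{tame}(b).

Add the equation for $\bar v$, equation \eqref{root}, and all the equations \eqref{jet2}, and apply $\PP$. The quadratic terms add up to $\tilde v\otimes\tilde v$, up to a negligible error. By \eqref{supplied}, the stresses $\widetilde S$ and $\Gamma$ cancel in pairs, except for $\widetilde S_\fa=S_\fa$ in generation $J$. We write the remaining error as a divergence using $\RR\PP$. Thus $(\tilde v,\tilde R+E_N)$ is a Reynolds pair on $I$, where
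\begin{equation}\label{C1}
\|\tilde v\|_{L^\infty C^1}+\|\tilde R\|_{L^\infty}\le M^{C_1},\qquad\|E_N\|_{L^\infty C^1}\le M^{C_1-N}
\end{equation}
for large $M$. The exponent $C_1\ge1$ depends only on $s$, and not on $N$.

\subsection{The energy and the size of the stress}
Let $\fa$ belong to the first generation. By \eqref{L2}, Lemma~\ref{sizes} and the lower bound in \eqref{mu}, we have $|w_\fa|_2^2\la\mu/\tau$ in cell units. In physical units, Lemma~\ref{tame}(b) gives
\[
\|w_\fa^\sharp(t)\|_{L^2}^2\la\frac{\Lambda_1^{-3}\mu}{t-t_\fa+\sigma_1^2h_1^2}
\]
during the lifetime of $\fa$. The first-generation jets alive at time $t$ have disjoint supports and belong to one period. Their launch times lie on a grid of spacing $\simeq\Theta_1/n\simeq\sigma_1^2h_1^2$, and each grid point is used by at most one class. By \eqref{class},
\[
\sum_{\text{generation }1}\|w_\fa^\sharp(t)\|_{L^2}^2\la\big(\|R\|_{L^\infty L^1}+M^{-1}\big)\sum_{k=1}^{7n}\frac1k\la\|R\|_{L^\infty L^1}+M^{-1}.
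\]

At any time only $O(1)$ classes are in their pulse. So later generations occupy $\lesssim\Lambda_1\lambda^{-4}$ cubes, with at most one jet of each generation in each cube. For $j\ge2$, we use \eqref{prod}, \eqref{vol} and Lemma~\ref{tame}(b) to get
\[
\sum_{\text{generation }j}\|w_\fa^\sharp(t)\|_{L^2}^2\la\Lambda_1\lambda^{-4}\,|K_j^*|\,h_j^{-2}\sigma_j^{-2}\la\kappa_J^{25}\lambda^{-2}\le\lambda^{-1}.
\]
To estimate $S_\fa^\sharp$, apply Lemma~\ref{tame}(b) to a tame cutoff which equals $1$ on $K_{J+1}^*$ and whose support obeys \eqref{vol}. With Lemma~\ref{sizes} this gives
\[
\sum_{\text{generation }J}\|S_\fa^\sharp(t)\|_{L^1}\la\Lambda_1\lambda^{-4}\cdot\Lambda_1^{-1}\kappa_J^{17}\le\lambda^{-3}.
\]
Since $\|z\|_{L^\infty L^2}\lesssim\|z\|_{\Mo}\la M^{-25}$, we conclude that
\begin{equation}\label{energy}
\|\tilde v-v\|_{L^\infty L^2}^2\la\|R\|_{L^\infty L^1}+M^{-1},\qquad\|\tilde R\|_{L^\infty L^1}\la M^{-5}.
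\end{equation}
No jets are alive on $I\setminus I'$, so there
\begin{equation}\label{ends}
\|\tilde v(t)-v(t)\|_{L^2}\la M^{-25}.
\end{equation}

\subsection{Removing the negligible error}\label{remove}
Fix an integer $N\ge12C_1+20$. Divide $I$ into equal intervals of length $\simeq M^{-3C_1}$. On each of them solve
\[
(\partial_t-\Delta)d=-\PP\dv\big(\tilde v\otimes d+d\otimes\tilde v+d\otimes d+E_N\big),
\]
with $d=0$ at the left endpoint. We have $\|k_t\|_{L^1}\lesssim t^{-1/2}$. By \eqref{C1}, the Duhamel map is therefore a contraction on a ball of $C^0_tC^1_x$, and $\|d\|_{L^\infty C^1}\lesssim M^{C_1-N}$.

On such an interval, both $(\tilde v+d,\tilde R)$ and $(\tilde v,\tilde R+E_N)$ are Reynolds pairs. Combine them by \eqref{glue}, with $\theta=1$ except on a final subinterval of length $M^{-N/2}$, where $\theta$ decreases linearly to $0$. The resulting velocities agree at the endpoints, so they define a Reynolds pair $(\hat v,\hat R)$ on $I$. It satisfies
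\[
\|\hat v-\tilde v\|_{L^\infty C^1}\lesssim M^{C_1-N},\qquad\|\hat R-\tilde R\|_{L^\infty}\lesssim M^{C_1-N/2}.
\]
Moreover, $\hat R=\tilde R$ outside the final subintervals.

Next combine $(\hat v,\hat R)$ and $(v,R)$ by \eqref{glue}, with $\theta=1$ on $I'$, $\theta=0$ at the endpoints of $I$, and $|\theta'|\le M^{20}$. Doing this on each component of $\mathcal B$, and keeping $(v,0)$ elsewhere, defines $(v',R')$. Property (i) is clear.

On $I\setminus I'$ we have $R=0$. By \eqref{ends}, the last two terms of \eqref{glue} have $L^1$ norm $\la M^{-5}$ there. Together with \eqref{energy}, this gives (iii) once $M$ is large in terms of $s,\varepsilon,T$. Property (ii) follows from \eqref{C1} if $b\ge2C_1+22$.

\subsection{The temporal support of $R'$}
The support of $R'$ is covered by three families of intervals.

The first family consists of the components of $\mathcal J$ which meet $[0,T]$, and the components of the sets $I\setminus I'$. These are $\lesssim M^4$ intervals of length $M^{-20}$. Since $s>1/2$, they contribute $\lesssim M^{-6}$ to $\sum|I_k|^s$.

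The second family consists of the final subintervals of Section~\ref{remove}. They contribute $\lesssim M^{3C_1-N/4}\le M^{-5}$.

The third family consists of the pulses of generation $J$. The launch times of the descendants of a jet depend only on its own launch time, and not on its cube. The first generation has $\lesssim n/\Theta_1\simeq\kappa_1^8\lambda^{16}$ distinct launch times. By \eqref{children}, the number of distinct pulses of generation $J$ is
\[
\lesssim\kappa_1^8\lambda^{16}\prod_{j=1}^{J-1}\sigma_j^{-2}\kappa_{j+1}^3\le\lambda^{2J+17}.
\]
By \eqref{par} we have $\Lambda_J\ge\lambda^{2J+6}$. So each of these pulses lies in an interval of length $\lambda^{-4J-14}$. By the choice of $J$, they contribute
\[
\lesssim\lambda^{2J+17-s(4J+14)}\le\lambda^{10-(4s-2)J}\le\lambda^{-1}.
\]

Finally, choose $b=b(s)\ge2C_1+22$ so large that $M^{-b}$ is smaller than each of the three lengths $M^{-20}$, $M^{-N/2}$ and $\lambda^{-4J-14}$. Enlarging every interval by $3M^{-b}$ on both sides changes $\sum|I_k|^s$ by a bounded factor. This gives (iv) for large $M$, and completes the proof of Proposition~\ref{iter}. \qed

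\end{document}
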